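# Horn's conjecture for the classical groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the recursive necessary conditions of Belkale and Kumar for Levi-movability are sufficient for every flag variety of a classical group, and for every cominuscule flag variety. This gives a Horn recursion for the eigencone of every classical group, including the remaining family $SO(2n)$. It also shows that a shifted Littlewood–Richardson coefficient vanishes exactly when one explicit ordinary Littlewood–Richardson coefficient does. Its vanishing can therefore be decided in deterministic time polynomial in the rank.

## 1. Introduction

Fix $s\ge2$. For a complex semisimple group $G$, let $\Gamma(G)$ be the set of $s$-tuples of dominant rational weights such that $V(N\lambda_1)\otimes\dots\otimes V(N\lambda_s)$ has a nonzero invariant for some $N\ge1$. Its closure is the *eigencone*. It parametrizes the tuples of coadjoint orbits of the compact form whose sum contains $0$.

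Let $P=LU$ be a standard parabolic subgroup and put $L'=[L,L]$. For a minimal coset representative $w\in W^P$, let $X_w\subset G/P$ be the Schubert variety of dimension $\ell(w)$. A tuple $(w_1,\dots,w_s)$ is *Levi-movable* [BK06] if the codimensions add up to $\dim G/P$ and general $L$-translates of the $w_i^{-1}X_{w_i}$ are transverse at the base point. Equivalently, the Belkale–Kumar product of the classes is a nonzero multiple of the point class. For cominuscule $P$ this is the ordinary cup product.

Let $x_P$ be the fundamental coweight of a maximal $P$. By [BS, BK06], a tuple of dominant rational weights lies in $\Gamma(G)$ if and only if

$$\sum_i\langle\lambda_i,w_ix_P\rangle\le0 \tag{1}$$

for all maximal $P$ and all Levi-movable $(w_i)$.

Horn's conjecture for $SL_n$ says that the tuples indexing (1) are themselves described by smaller eigencones. Belkale and Kumar [BK06, §1.3; BK10, §1.3] posed the corresponding problems for other groups:

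* **(A)** Describe $\Gamma(G)$ by inequalities, possibly recursively, without using cohomology.
* **(B)** Characterize Levi-movability recursively.

### Previous results

* Type $A$ is due to Klyachko [Kly] and Knutson–Tao [KT]. Belkale [Bel] gave a geometric proof, and Richmond [Ri] solved (B) for partial flag varieties.
* Belkale and Kumar [BK06] found recursive necessary conditions for (B), their *refined character inequalities*. They showed that these suffice when $P$ is a Borel subgroup.
* Purbhoo and Sottile [PS] solved (B) for cominuscule $P$, with a different system of inequalities.
* Belkale and Kumar [BK10] solved (A), and (B) for maximal $P$, in types $B$ and $C$. They point out that their key intersection theorem is false for $SO(2n)$. Ressayre's irredundant solution of (A) [Re] also covers only types $A$, $B$ and $C$.

Tensor saturation for $\mathrm{Spin}(2n)$ was recently announced [OAI]. It does not by itself give a recursion, because Schubert constants of type $D$ are not identified with tensor multiplicities as they are for Grassmannians. We do not use it.

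### New results

For a character $c$ of the connected centre of $L$, let $\Phi_c$ be the set of roots of $U$ that restrict to $c$. Put

$$\Phi_c(w)=\Phi_c\cap w^{-1}\Phi^+,\qquad \kappa_c(w)=\sum_{\beta\in\Phi_c(w)}\beta .$$

**Theorem A.** *Suppose that all simple factors of $G$ are classical, or that $G$ is simple and $P$ is cominuscule. Then $(w_1,\dots,w_s)$ is Levi-movable if and only if, for every $c$,*

* (a) $\sum_i|\Phi_c(w_i)|=|\Phi_c|$, *and*
* (b) *the tuple $(\kappa_c(w_1),\dots,\kappa_c(w_s))$, restricted to $L'$, lies in $\Gamma(L')$.*

Necessity is due to Belkale and Kumar: written out as inequalities, (b) is their refined character inequalities. The new statement is sufficiency outside type $A$ and the Borel case.

Define $\mathrm{Horn}(G)$ recursively, starting with a point for the trivial group. It consists of the dominant rational tuples that satisfy (1) for every maximal $P$ and every $(w_i)$ satisfying (a) and (b), with $\mathrm{Horn}(L')$ in place of $\Gamma(L')$.

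**Theorem B.** *If all simple factors of $G$ are classical, then $\Gamma(G)=\mathrm{Horn}(G)$.*

To my knowledge, this is the first Horn recursion in type $D$. Here is its explicit form.

A real skew-symmetric $2n\times2n$ matrix is $SO(2n)$-conjugate to a direct sum of blocks $\lambda_j\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ with $\lambda_1\ge\dots\ge\lambda_{n-1}\ge|\lambda_n|$. Let $\mathcal D_n$ be the set of tuples $(\lambda^1,\dots,\lambda^s)$ coming from matrices with sum zero. Put $\bar j=2n+1-j$ and $\lambda_{\bar j}=-\lambda_j$.

For $I\subset[2n]$ with $I\cap\bar I=\emptyset$, put $I^\circ=[2n]\setminus(I\cup\bar I)$. For a set $A$, put $p_A(j)=\#\{a\in A\setminus\{j\}:a+j\le2n\}$. Listing indices in increasing order, define

$$\alpha(I)=(p_I(a))_{a\in I},\quad \beta(I)=(p_{I^\circ}(a))_{a\in I},\quad \gamma(I)=\big(p_I(j)-p_I(\bar j)\big)_{j\in I^\circ\cap[n]},$$

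except that the last entry of $\gamma(I)$ is multiplied by $(-1)^{|I\setminus[n]|}$.

**Corollary C.** *For $n\ge2$, the cone $\mathcal D_n$ is cut out of the dominant chambers by the inequalities*

$$\sum_i\sum_{a\in I_i}\lambda^i_a\le0 .$$

*Here $I_1,\dots,I_s$ range over the sets as above, of a common size $k\in\{1,\dots,n-2\}\cup\{n\}$, such that:*

1. *some Hermitian matrices with spectra $\alpha(I_i)$ have sum $(k-1)\,\mathrm{Id}_k$;*
2. *some Hermitian matrices with spectra $\beta(I_i)$ have sum $2(n-k)\,\mathrm{Id}_k$;*
3. *if $k<n$, then $(\gamma(I_i))_i\in\mathcal D_{n-k}$; if $k=n$, then all $|I_i\setminus[n]|$ have the same parity.*

Finally, let $f_{\lambda\mu}^\nu$ be the structure constants of the Schur $P$-functions, indexed by strict partitions. They do not satisfy saturation, and Robichaux, Yadav and Yong asked whether their vanishing can be decided in polynomial time [RYY, Remark 7.7, Problem 7.8]. The best previous result is the randomized algorithm of Pak and Robichaux [PR], for input in unary.

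Let $\tilde\lambda=(\lambda_1,\dots,\lambda_\ell\mid\lambda_1-1,\dots,\lambda_\ell-1)$, in Frobenius notation, be the double of $\lambda$.

**Corollary D.** *We have $f_{\lambda\mu}^\nu\ne0$ if and only if the Littlewood–Richardson coefficient $c_{\tilde\lambda\tilde\mu}^{\tilde\nu}$ is nonzero. Hence vanishing of $f_{\lambda\mu}^\nu$ is decidable in deterministic polynomial time, for input in unary. More generally, vanishing of a Belkale–Kumar structure constant of any classical $G/P$ is decidable in deterministic time polynomial in the rank.*

We do not treat binary input, or the non-cominuscule parabolics of the exceptional groups.

### Method

The starting point is the idea of Baldoni, Vergne and Walter [BVW]. They apply Schofield's argument [Sch] to Hom and Ext of filtered spaces, and show that a determinant is nonzero once its weight lies in a smaller moment cone. We carry this from $\mathrm{Hom}(E,F)$ to $\mathrm{Sym}^2E$, $\Lambda^2E$, and $E\otimes F$ with $F$ orthogonal or symplectic.

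The tangent space method comes from [Bel], and the use of Kleiman's theorem on orbits in the tangent space comes from [PS]. The comparison of $\mathrm{Sym}^2$ with $\Lambda^2$ in the symplectic case follows [BK10]. The main new ingredients are Proposition 3.1 and Section 5.

## 2. Filtered spaces

An *object* is a finite-dimensional complex vector space $M$ with $s$ filtrations $M_i^{\ge t}$, $t\in\mathbb R$. For each $i$ there is a basis whose vectors carry real *weights*, and $M_i^{\ge t}$ is spanned by those of weight at least $t$. The weight at $i$ of a vector $v\neq0$ is the largest $t$ with $v\in M_i^{\ge t}$.

A *morphism* $M\to N$ is a linear map taking each $M_i^{\ge t}$ into $N_i^{\ge t}$. A bijective morphism need not be an isomorphism.

Subspaces, quotients, duals and tensor products carry the induced filtrations. One filtration and any chain of subspaces have a common adapted basis. Hence the standard identifications of subquotients, such as $(M\otimes N)/(R\otimes N)=(M/R)\otimes N$, are isomorphisms of objects.

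Define $H^0(M)$ and $H^1(M)$ as the kernel and cokernel of

$$M\longrightarrow\bigoplus_{i=1}^s M/M_i^{\ge0}. \tag{2}$$

Write $h^0,h^1$ for their dimensions and $\chi=h^0-h^1$. So $\chi(M)$ is $\dim M$ minus the total number of negative weights. Elements of $H^0$ are *sections*, and $M$ is *acyclic* if $H^0=H^1=0$. Sections of $M\otimes N$ are the morphisms $M^*\to N$.

We use the following facts without comment.

* A subspace and its quotient give a six-term exact sequence.
* An injective morphism is injective on $H^0$.
* A surjective morphism is surjective on $H^1$.

Write $S^+=\mathrm{Sym}^2$ and $S^-=\Lambda^2$. Counting weights gives

$$\chi(S^+M)=\chi(S^-M)+\chi(M). \tag{3}$$

An *orthogonal* ($\varepsilon=+$) or *symplectic* ($\varepsilon=-$) object $F$ has a nondegenerate $\varepsilon$-symmetric form that identifies $F$ and $F^*$ as objects. Its *group* is $SO(F)$ or $Sp(F)$. An object without a form is *plain*, and its group is the general linear group.

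A *translate* of an object is obtained by moving its $s$ filtrations independently by elements of its group. "General" means "for a dense open set of translates". In a pair $(E,F)$, the two objects are translated independently.

**Lemma 2.1.** *Let a connected group $L$ act on a smooth variety $Z$ with finitely many orbits. For each $i$, partition $Z$ into finitely many smooth locally closed cells, and translate this partition by $l_i\in L$. For general $(l_i)$ and every $z\in Z$, the map*

$$\mathfrak lz\to\bigoplus_i\mathfrak lz/(\mathfrak lz\cap T_zC_i)$$

*is surjective, where $C_i$ is the cell of the $i$-th translated partition containing $z$.*

*Proof.* Stratify the intersection of each cell with each orbit by smooth subvarieties. Apply Kleiman's theorem [Kle], inside each orbit, to the finitely many $s$-tuples of strata. ∎

**Lemma 2.2.** *Let $E$ be plain and let $(E,F)$ be general.*

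1. *Let $V$ be $E$, $S^\pm E$ or $E\otimes F$, and let $L$ be the product of the groups. Then $H^1(\mathfrak lx)=0$ for every $x\in H^0(V)$.*
2. *$H^1(R^*\otimes E/R)=0$ for every subspace $R\subset E$.*
3. *Suppose $F$ has an $\varepsilon$-symmetric form. For every subspace $I\subset F$, with radical $J=I\cap I^\perp$,*
$$H^1(I^*\otimes F/I)\cong H^1(S^\varepsilon J^*),\qquad H^1(S^{-\varepsilon}J^*)=0 .$$
*If moreover $H^0(S^{-\varepsilon}J^*)=0$, then $H^1(J^*\otimes J^\perp/J)=0$.*

*Proof.* All the actions below have finitely many orbits, by linear algebra and Witt's theorem.

For (1), apply Lemma 2.1 to $V$, with cells $V_i^{\ge0}$ and its complement. For (2), apply it to the Grassmannians of $E$, with cells the orbits of the stabilizer in $GL(E)$ of the $i$-th filtration. The tangent space at $R$ to such a cell is $(R^*\otimes E/R)_i^{\ge0}$.

For (3), use the same kind of cells in the Grassmannians of $F$, with $L$ the group of $F$. We get $H^1(T_I)=0$, where $T_I\subset I^*\otimes F/I$ is the tangent space to the orbit of $I$.

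For $\varphi:I\to F$, put $q_\varphi(u,v)=\langle\varphi u,v\rangle+\langle u,\varphi v\rangle$. The map $\varphi$ extends to an element of $\mathfrak l$ exactly when $q_\varphi=0$. The forms $q_\psi$ with $\psi\in\mathrm{End}(I)$ are exactly the $\varepsilon$-symmetric forms vanishing on $J\times J$. So $T_I$ is the kernel of the quotient map

$$I^*\otimes F/I\to J^*\otimes F/J^\perp=J^*\otimes J^*\to S^\varepsilon J^* .$$

This gives the isomorphism. Applied to $J$ itself, it shows that $T_J$ contains $J^*\otimes J^\perp/J$ with quotient $S^{-\varepsilon}J^*$. Since $H^1(T_J)=0$, the other two assertions follow. ∎

## 3. Symmetric and exterior squares

**Proposition 3.1.** *Let $E$ be a general plain object and fix a sign. There is a subspace $R\subset E$ such that $R\otimes E/R$ is acyclic and*

$$\chi(S^\pm R)=h^0(S^\pm E),\qquad \chi(S^\pm(E/R))=-h^1(S^\pm E).$$

*Proof.* Write $R\cdot E$ for the image of $R\otimes E$ in $S^\pm E$. The subspaces $R$ with $H^1(R\cdot E)=0$ are closed under sums. Let $R$ be the largest one.

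Let $x$ be a section of $S^\pm E$, and let $R_x$ be the smallest subspace with $x\in S^\pm R_x$. Then $\mathfrak{gl}(E)x=R_x\cdot E$, so $R_x\subset R$ by Lemma 2.2(1). Therefore $H^0(S^\pm R)=H^0(S^\pm E)$.

Next let $\varphi:R^*\to E/R$ be a section of $R\otimes E/R$, with image $R'/R$. It gives a surjective morphism

$$R^*\otimes E/R\longrightarrow (R'/R)\cdot(E/R)=(R'\cdot E)/(R\cdot E).$$

The source has $H^1=0$ by Lemma 2.2(2). Hence $H^1(R'\cdot E)=0$, so $R'=R$ and $\varphi=0$.

Now consider the exact sequence

$$0\to S^\pm R\to R\cdot E\to R\otimes E/R\to0 .$$

The middle term has $H^1=0$ and the last has $H^0=0$. So $R\otimes E/R$ is acyclic and $H^1(S^\pm R)=0$. This proves the first formula. The second follows by additivity of $\chi$. ∎

**Corollary 3.2.** *Let $E$ be a general plain object.*

1. *$H^0(E)=0$ or $H^1(E)=0$.*
2. *If $H^1(S^+E)=0$, then $H^1(S^-E)=0$.*
3. *If $H^1(S^-E)=H^1(E)=0$, then $H^1(S^+E)=0$.*
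4. *If $H^0(S^-E)=0$, then $h^0(E)\le1$ and $H^0(E\otimes E)=H^0(E)\otimes H^0(E)$.*

*Proof.* (1) For a nonzero section $x$ we have $\mathfrak{gl}(E)x=E$. Apply Lemma 2.2(1).

(2) Take $R$ from Proposition 3.1 for $S^-$, and put $Q=E/R$. Then $H^1(S^+Q)=0$, and $S^+H^0(Q)\subset H^0(S^+Q)$. By (3),

$$-h^1(S^-E)=\chi(S^+Q)-\chi(Q)\ge h^0(S^+Q)-h^0(Q)\ge0 .$$

(3) Take $R$ for $S^+$, and put $Q=E/R$. Both $S^-Q$ and $Q$ have $H^1=0$. So $-h^1(S^+E)=\chi(S^-Q)+\chi(Q)\ge0$.

(4) The inclusion $\Lambda^2H^0(E)\subset H^0(S^-E)$ gives $h^0(E)\le1$. Taking $R$ for $S^+$, we get

$$h^0(E\otimes E)=h^0(S^+E)=\chi(S^-R)+\chi(R)\le h^0(E).\qquad∎$$

## 4. Tensor products

The next lemma is our form of Schofield's argument. It needs no genericity.

**Lemma 4.1.** *Let $R\subset M$ and $I\subset N$ satisfy*

$$H^1(R^*\otimes M/R)=0,\qquad H^1(R\otimes N+M\otimes I)=0 .$$

*Then there is a chain $I=I_0\subset\dots\subset I_r=K\subset N$ such that $H^1(M\otimes K)=0$ and each $I_j/I_{j-1}$ receives a surjective morphism from $R^*$.*

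*Proof.* Suppose there is a nonzero morphism $R^*\to N/I$, with image $I'/I$. Then

$$(R\otimes N+M\otimes I')/(R\otimes N+M\otimes I)=(M/R)\otimes(I'/I)$$

receives a surjective morphism from $(M/R)\otimes R^*$. So the hypothesis also holds for $I'$.

Repeat this until reaching $K$ with $H^0(R\otimes N/K)=0$. The conclusion follows from

$$0\to M\otimes K\to R\otimes N+M\otimes K\to R\otimes N/K\to0.\qquad∎$$

From now on $E$ is plain. Call the pair $(E,F)$ *unstable* if one of the following holds.

* **(U1)** Some subspace $R'\subset E$ has $\chi(R'\otimes F)>0$.
* **(U2)** $F$ is orthogonal, and some isotropic $K\subset F$ has $\chi(E\otimes K)>\chi(E\otimes K^*)$.

For a nonzero section $x$ of $E\otimes F$, its *supports* are the smallest subspaces $R\subset E$ and $I\subset F$ with $x\in R\otimes I$. It gives bijective morphisms $R^*\to I$ and $I^*\to R$. If $F$ has a form, put $J=I\cap I^\perp$.

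**Lemma 4.2.** *Let $(E,F)$ be general and let $x$ be a nonzero section. If $H^1(I^*\otimes F/I)=0$, then (U1) holds.*

*Proof.* We have $E\otimes I\subset\mathfrak lx\subset R\otimes F+E\otimes I$. The quotient of the last space by $\mathfrak lx$ receives a surjective morphism from $R\otimes F/I$, and hence from $I^*\otimes F/I$. By Lemma 2.2(1), $H^1(R\otimes F+E\otimes I)=0$.

Apply Lemma 4.1 with the two factors exchanged. It gives $R'\supset R$ with $H^1(R'\otimes F)=0$. Since $x$ is a section of $R'\otimes F$, we get $\chi(R'\otimes F)>0$. ∎

**Lemma 4.3.** *Suppose $F$ has a form and $H^0(E\otimes F)\ne0$ for general $(E,F)$. Then every dense open set of translates contains a pair with a nonzero section for which $J^*$ is a general plain object.*

*Proof.* Take a pair in the open set and a nonzero section $x$. Write $I=J\oplus M$, and choose an isotropic $J'\subset M^\perp$ dual to $J$. Let $GL(J)$ act isometrically on $J\oplus J'$ and trivially on its orthogonal complement. This action preserves $I$. Let it act on $R\cong I^*$ contragrediently, and trivially on a complement of $R$ in $E$.

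This embeds $GL(J)$ in the stabilizer of $x$. Translate the pair by $h\in GL(J)^s$. Then $x$ remains a section, and the filtrations of $J$ are translated by $h$. The pair stays in the given open set for a nonempty open set of $h$. As $GL(J)^s$ is irreducible, a general $h$ works. ∎

**Proposition 4.4.** *Let $F$ be plain or symplectic. If $H^0(E\otimes F)\ne0$ for general $(E,F)$, then the unstable translates are dense.*

*Proof.* If $F$ is plain, combine Lemmas 2.2(2) and 4.2.

If $F$ is symplectic, choose $x$ by Lemma 4.3. Lemma 2.2(3) gives $H^1(S^+J^*)=0$, so $H^1(S^-J^*)=0$ by Corollary 3.2(2). By Lemma 2.2(3) again, $H^1(I^*\otimes F/I)=0$. Apply Lemma 4.2. ∎

## 5. The orthogonal case

For orthogonal $F$, the space $H^1(I^*\otimes F/I)$ can be nonzero. This is the failure of transversality in type $D$. We use a hypothesis on $\Lambda^2E$ to produce an isotropic destabilizing subspace instead.

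**Lemma 5.1.** *Let $(E,F)$ be general, with $F$ orthogonal. If a nonzero section $x$ has $H^0(E\otimes R)=0$, then (U2) holds.*

*Proof.* The morphism $F\cong F^*\to I^*\to R$ has kernel $I^\perp$. Tensoring with $E$ gives a morphism $\pi:E\otimes F\to E\otimes R$ with kernel $E\otimes I^\perp$. The section $\pi(x)$ is zero, so $I$ is isotropic.

Every linear map $I\to I^\perp$ extends to an element of $\mathfrak{so}(F)$. Therefore

$$\mathfrak lx\cap\ker\pi=R\otimes I^\perp+E\otimes I .$$

The quotient of $\mathfrak lx$ by this subspace injects into $E\otimes R$, so it has no sections. Since $H^1(\mathfrak lx)=0$, we get $H^1(R\otimes I^\perp+E\otimes I)=0$.

By Lemma 2.2(2), we can apply Lemma 4.1 with $M=E$ and $N=I^\perp$. The resulting $K\supset I$ has $H^1(E\otimes K)=0$. Since $x$ is a section, $\chi(E\otimes K)>0$.

Every successive quotient of the chain $0\subset I_0\subset\dots\subset I_r=K$ receives a surjective morphism from $R^*$. So $K^*$ is an iterated extension of objects that inject into $R$. It follows in turn that

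$$H^0(E\otimes K^*)=0,\qquad H^0(R\otimes K^*)=0,\qquad H^0(K^*\otimes K^*)=0 .$$

The form on $F$ restricts to a section of $K^*\otimes K^*$, so $K$ is isotropic. Finally, $\chi(E\otimes K^*)\le0<\chi(E\otimes K)$. ∎

**Proposition 5.2.** *Let $F$ be orthogonal, and suppose the weights of $E$ at each $i$ are distinct. If $H^0(\Lambda^2E)=0$ and $H^0(E\otimes F)\ne0$ for general $(E,F)$, then the unstable translates are dense.*

*Proof.* If $H^0(E)=0$, then $H^0(E\otimes E)=0$ by Corollary 3.2(4), and Lemma 5.1 applies. By the same corollary, the only other case is

$$H^0(E)=\mathbb Ce,\qquad H^0(E\otimes E)=\mathbb C\,e\otimes e. \tag{4}$$

Put $D=\mathbb Ce$ and $E_1=E/D$. We have $H^1(D)=0$, and $H^1(E)=0$ by Corollary 3.2(1). So $E_1$ is acyclic.

We will change some weights below. Only finitely many changes can occur, and they commute with translation. So we may take the pair to be general for all of them.

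*Step 1: we may assume that $e$ has weight $0$ at every $i$.*

Let $t_i\ge0$ be the weight of $e$ at $i$. The subobject $D\otimes E_1$ of $\Lambda^2E$ has no sections, and $H^1(D^*\otimes E_1)=0$ by Lemma 2.2(2). Hence

$$\chi(D\otimes E_1)\le0\le\chi(D^*\otimes E_1).$$

The left side minus the right side is the number of weights of $E_1$ in $[-t_i,t_i)$, summed over $i$. So there are none. Since the weights of $E$ are distinct, $t_i$ is its only weight in $[-t_i,t_i]$.

At each $i$, replace all weights of $E$ and $F$ in $[-t_i,t_i]$ by $0$. The object $F$ remains orthogonal. Let $a$ be a weight of $E$, and let $b$ be $0$ or a weight of $E$ or $F$. The replacement does not change whether $a+b\ge0$. So it preserves the hypotheses, (4), (U1) and (U2).

Now $D$ is the trivial object $\mathbb C$. As $\Lambda^2E/(D\otimes E_1)=\Lambda^2E_1$ and $E_1$ is acyclic, we also have $H^0(\Lambda^2E_1)=0$.

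*Step 2: the transverse case.*

Choose a pair and a section $x$ by Lemma 4.3. By Lemma 2.2(3), $H^1(\Lambda^2J^*)=0$.

Suppose $H^1(J^*)=0$. Then $H^1(S^+J^*)=0$ by Corollary 3.2(3). So $H^1(I^*\otimes F/I)=0$, and Lemma 4.2 gives (U1). By Corollary 3.2(1), we may therefore assume

$$H^1(J^*)\ne0,\qquad H^0(J^*)=0. \tag{5}$$

*Step 3: $I$ is isotropic.*

Pull the form back along $x:E^*\to F$. The result is a section of $E\otimes E$, so it is a multiple of $e\otimes e$. Suppose it is nonzero.

Then $J=x(E_1^*)$, so $J^*$ injects into $E_1$ by a morphism. Hence $H^0(\Lambda^2J^*)=0$, and Lemma 2.2(3) gives $H^1(J^*\otimes J^\perp/J)=0$.

Also $x$ induces a nonzero morphism $\mathbb C=E^*/E_1^*\to J^\perp/J$. Its dual is a surjective morphism $J^\perp/J\to\mathbb C$. So $H^1(J^*)=0$, contradicting (5). Thus $I=J$.

*Step 4: removing the section $e$.*

If $e\notin R$, then $H^0(E\otimes R)=0$ by (4), and Lemma 5.1 applies. So suppose $e\in R$.

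The morphism $\Lambda^2I^*\to\Lambda^2R$ is bijective. Its source has $H^1=0$ and its target has $H^0=0$, so

$$\chi(\Lambda^2I^*)\ge0\ge\chi(\Lambda^2R).$$

It must therefore map $(\Lambda^2I^*)_i^{\ge0}$ onto $(\Lambda^2R)_i^{\ge0}$ for every $i$.

Let $f\in I^*$ be the preimage of $e$. By (5), $f$ has negative weight at some index $i$, which we now fix. Suppose some $g\in I^*$ has weight $0$ at $i$. Then $f\wedge g$ has negative weight, while its image $e\wedge x(g)$ has nonnegative weight. This is impossible, so $0$ is not a weight of $I$ at $i$.

Choose $\delta>0$ smaller than the absolute value of every nonzero weight of $E$ and $F$. Form $E^-$ from $E$ by replacing the weight $0$ at $i$ by $-\delta$. Since $0$ is not a weight of $I$ at $i$, the tensor $x$ is still a section of $E^-\otimes F$. On the other hand, $e\otimes e$ now has negative weight at $i$, so $H^0(E^-\otimes E^-)=0$ by (4).

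Lemma 5.1 gives an isotropic $K$ with $\chi(E^-\otimes K)>\chi(E^-\otimes K^*)$. Replacing $E^-$ by $E$ adds to the two sides the multiplicity of the weight $0$ at $i$ in $K$ and in $K^*$, respectively. These multiplicities are equal, so (U2) holds for $(E,F)$. ∎

## 6. Proof of Theorem A

Filter any $L$-module by the eigenvalues of the coweights $w_i^{-1}\rho^\vee$, and translate these filtrations by $(l_i)\in L^s$. The coweights are regular and $L$-dominant. So the translates are parametrized by $Y=(L/B_L)^s$, where $B_L$ is the standard Borel subgroup of $L$.

Write $\mathfrak g/\mathfrak p=\bigoplus_cV_c$, where $V_c$ has roots $-\Phi_c$. The subspace $(\mathfrak g/\mathfrak p)_i^{\ge0}$ is the tangent space to $l_iw_i^{-1}X_{w_i}$ at the base point. Therefore:

> $(w_i)$ is Levi-movable if and only if every $V_c$ is acyclic for general translates.

Fix $c$ and put $V=V_c$. Condition (a) says that $\chi(V)=0$. Let $\mathcal L$ be the line bundle on $Y$ with fibre $\bigotimes_i\det(V/V_i^{\ge0})$. By Borel–Weil,

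$$H^0(Y,\mathcal L^N)=\bigotimes_iV_L(N\kappa_c(w_i))^* .$$

So (b) says that some positive power of $\mathcal L$ has a nonzero $L'$-invariant section.

If $V$ is generally acyclic, then $\chi(V)=0$ and the determinant of (2) is such a section. This proves necessity.

### The Hilbert–Mumford inequality

Assume (a) and (b), and let $\sigma$ be a nonzero invariant section. For a cocharacter $\mu$ of $L$, let $V^{(k)}$ be the sum of the eigenspaces of $\mu$-weight at least $k$. Put $\mathrm{gr}_k=V^{(k)}/V^{(k+1)}$. We claim that on the dense open set $\{\sigma\ne0\}$,

$$\sum_kk\,\chi(\mathrm{gr}_k)\le0\quad\text{for every }\mu. \tag{6}$$

Central cocharacters act on $V$ by scalars, and $\chi(V)=0$. So it suffices to treat cocharacters of $L'$, which have trace zero on $V$.

At the point $\lim_{t\to0}\mu(t)y$, each $V_i^{\ge0}$ is replaced by its associated graded subspace. So $\mu$ acts on the fibre of $\mathcal L$ there with weight

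$$\sum_kk\big(\dim\mathrm{gr}_k-\chi(\mathrm{gr}_k)\big)=-\sum_kk\,\chi(\mathrm{gr}_k).$$

If $\sigma(y)\ne0$, this weight is nonnegative, because $\mu(t)\sigma(y)=\sigma(\mu(t)y)$ has a limit. This proves (6).

### Classical groups

Both sides of the theorem depend only on the root system and decompose over the simple factors. So we may take $G=GL_n$, $Sp_{2n}$ or $SO_n$.

For $GL_n$, each $V_c$ is a tensor product of two independently translated plain objects.

Otherwise $P$ stabilizes an isotropic flag, and $L$ is the product of groups $GL(E_j)$ and the group of an $\varepsilon$-symmetric space $F$. If $F$ is orthogonal of dimension $2$, add a maximal isotropic subspace to the flag. This does not change $P$, and it makes $F=0$. The modules $V_c$ are then the nonzero ones among

$$S^{-\varepsilon}E_j,\qquad E_j\otimes F,\qquad E_j\otimes E_l,\quad E_j\otimes E_l^*\quad(j<l).$$

The weights of $E_j$ at each $i$ are distinct, because $\rho^\vee$ is regular. Since $\chi(V_c)=0$, it suffices to show that $H^0(V_c)=0$ for general translates.

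First let $V=S^{-\varepsilon}E$ with $E=E_j$. Take $R$ from Proposition 3.1, and let $\mu$ have weight $1$ on $R$ and $0$ on a complement. Then (6) reads

$$2h^0(V)=2\chi(S^{-\varepsilon}R)+\chi(R\otimes E/R)\le0 .$$

So $H^0(V)=0$. In the orthogonal case this gives $H^0(\Lambda^2E_j)=0$ for every $j$.

Now let $V$ be one of the tensor products. Inequality (6) excludes (U1): take $\mu$ with weight $1$ on $R'$ and $0$ on a complement. It also excludes (U2): take $\mu$ with weights $1,0,-1$ on $K$, $K^\perp/K$ and $F/K^\perp=K^*$. So the unstable translates are not dense. Propositions 4.4 and 5.2 give $H^0(V)=0$.

### The two exceptional cominuscule varieties

Here $V=\mathfrak g/\mathfrak p$ has dimension $16$ for $E_6$ and $27$ for $E_7$. We use the standard description of the $L$-orbits [RRS].

Each nonzero orbit contains a sum $x$ of root vectors for $r$ orthogonal roots. Here $r\le2$ for $E_6$ and $r\le3$ for $E_7$, and the largest $r$ gives the open orbit. Let $\mu$ be the sum of the corresponding coroots. Then $x\in V^{(2)}$ and $\mathfrak lx=V^{(1)}$. For the non-open orbits, the graded dimensions are:

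| | $\mathrm{gr}_0$ | $\mathrm{gr}_1$ | $\mathrm{gr}_2$ |
|---|---|---|---|
| $E_6$, $r=1$ | 5 | 10 | 1 |
| $E_7$, $r=1$ | 10 | 16 | 1 |
| $E_7$, $r=2$ | 1 | 16 | 10 |

Suppose a general translate of $V$ has a nonzero section $x$, and conjugate $\mu$ accordingly. Then $H^1(V)\ne0$, since $\chi(V)=0$. Lemma 2.1 gives $H^1(V^{(1)})=0$. So the orbit is not open, and $\chi(V^{(1)})>0$.

The left side of (6) is $\chi(V^{(1)})+\chi(V^{(2)})$. To reach a contradiction, it suffices to show $H^1(V^{(2)})=0$. If $r=1$, this holds because $V^{(2)}=\mathbb Cx$.

Let $r=2$, and let $Q\subset L$ be the parabolic subgroup of $\mu$. Lemma 2.1, applied to the Schubert cells of $L/Q$, gives $H^1(\mathfrak l/\mathfrak q)=0$. The action induces a morphism

$$(\mathfrak l/\mathfrak q)\otimes\mathrm{gr}_1\to\mathrm{gr}_0,$$

which is the perfect pairing of the two half-spin representations of $\mathrm{Spin}_{10}$.

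A nonzero section of $\mathrm{gr}_1$ would therefore give a surjective morphism $\mathfrak l/\mathfrak q\to\mathrm{gr}_0$. Then $H^1(\mathrm{gr}_0)=0$, and so $H^1(V)=0$, which is false. Hence $H^0(\mathrm{gr}_1)=0$. Together with $H^1(V^{(1)})=0$, this gives $H^1(V^{(2)})=0$. Theorem A is proved. ∎

## 7. Proofs of the consequences

**Theorem B.** Use induction on the rank. The simple factors of each $L'$ are classical, so $\mathrm{Horn}(L')=\Gamma(L')$. By Theorem A, the tuples defining $\mathrm{Horn}(G)$ are exactly the Levi-movable ones. Now apply (1). ∎

**Corollary C.** Put $e_{\bar j}=-e_j$. For $j\ne a,\bar a$, the root $e_a+e_j$ is positive exactly when $a+j\le2n$.

For maximal $P$, the coweight $wx_P$ is a fixed positive multiple of $\sum_{a\in I}e_a$, where $I\cap\bar I=\emptyset$ and $|I|=k\ne n-1$. For $k=n$, the parity of $|I\setminus[n]|$ distinguishes the two parabolics. The sets $w\Phi_c$ are

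$$\{e_a+e_b:a<b\text{ in }I\}\qquad\text{and}\qquad\{e_a+e_j:a\in I,\ j\in I^\circ\}.$$

The sums of their positive roots are, respectively,

$$\sum_{a\in I}p_I(a)e_a\qquad\text{and}\qquad\sum_{a\in I}p_{I^\circ}(a)e_a+\sum_{j\in I^\circ\cap[n]}\big(p_I(j)-p_I(\bar j)\big)e_j .$$

Applying $w^{-1}$ gives the weights $\alpha(I)$ and $(\beta(I),\gamma(I))$ of $GL_k\times SO_{2n-2k}$. The sign in $\gamma(I)$ arises because $w$ has an even number of sign changes. So (a) and (b) become conditions 1–3, and Theorem B applies. ∎

**Corollary D.** Take the Lagrangian Grassmannian of $Sp_{2n}$, with $n=\max(\lambda_1,\mu_1,\nu_1)$. It is cominuscule, with $L=GL_n$. Its Schubert classes multiply as Schur $Q$-functions [Pr], so its structure constants are the $f_{\lambda\mu}^\nu$ up to powers of $2$.

For the class of $\lambda$, the set $\Phi_c(w)$ is the shifted diagram

$$\{e_a+e_b:a\le b\le a+\lambda_a-1\}.$$

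The sum of these roots is $\tilde\lambda$. For the Poincaré dual of the class of $\nu$, the sum is $(n+1-\tilde\nu_n,\dots,n+1-\tilde\nu_1)$.

Condition (a) says that $|\lambda|+|\mu|=|\nu|$. Since $|\tilde\lambda|=2|\lambda|$, conditions (a) and (b) together say that $c_{N\tilde\lambda,N\tilde\mu}^{N\tilde\nu}\ne0$ for some $N$. By saturation [KT], this is equivalent to $c_{\tilde\lambda\tilde\mu}^{\tilde\nu}\ne0$. That condition is decidable in polynomial time [DM, MNS].

For the last assertion, take $s=3$. A tensor multiplicity of a classical group counts the lattice points of a rational polytope. This polytope is given by polynomially many inequalities, homogeneous linear in the coordinates and the highest weights [BZ; see also DM]. So membership in $\Gamma(L')$ is feasibility of a linear program. Theorem A requires at most one such test for each root of $U$. ∎

## References

* [BVW] V. Baldoni, M. Vergne, M. Walter, *Horn inequalities and quivers*, arXiv preprint, April 2018.
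* [Bel] P. Belkale, *Geometric proofs of Horn and saturation conjectures*, J. Algebraic Geom. 15 (2006).
* [BK06] P. Belkale, S. Kumar, *Eigenvalue problem and a new product in cohomology of flag varieties*, Invent. Math. 166 (2006).
* [BK10] P. Belkale, S. Kumar, *Eigencone, saturation and Horn problems for symplectic and odd orthogonal groups*, J. Algebraic Geom. 19 (2010).
* [BS] A. Berenstein, R. Sjamaar, *Coadjoint orbits, moment polytopes, and the Hilbert–Mumford criterion*, J. Amer. Math. Soc. 13 (2000).
* [BZ] A. Berenstein, A. Zelevinsky, *Tensor product multiplicities, canonical bases and totally positive varieties*, Invent. Math. 143 (2001).
* [DM] J. De Loera, T. McAllister, *On the computation of Clebsch–Gordan coefficients and the dilation effect*, Experiment. Math. 15 (2006).
* [Kle] S. Kleiman, *The transversality of a general translate*, Compositio Math. 28 (1974).
* [Kly] A. Klyachko, *Stable bundles, representation theory and Hermitian operators*, Selecta Math. 4 (1998).
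* [KT] A. Knutson, T. Tao, *The honeycomb model of $GL_n(\mathbb C)$ tensor products I*, J. Amer. Math. Soc. 12 (1999).
* [MNS] K. Mulmuley, H. Narayanan, M. Sohoni, *Geometric complexity theory III*, J. Algebraic Combin. 36 (2012).
* [OAI] OpenAI, *Tensor saturation for even spin groups*, preprint, September 2026.
* [PR] I. Pak, C. Robichaux, *Vanishing of Schubert coefficients in probabilistic polynomial time*, arXiv:2509.16467.
* [Pr] P. Pragacz, *Algebro-geometric applications of Schur S- and Q-polynomials*, Lecture Notes in Math. 1478 (1991).
* [PS] K. Purbhoo, F. Sottile, *The recursive nature of cominuscule Schubert calculus*, Adv. Math. 217 (2008).
* [Re] N. Ressayre, *A cohomology free description of eigencones in type A, B and C*, arXiv:0908.4557.
* [Ri] E. Richmond, *A partial Horn recursion in the cohomology of flag varieties*, arXiv:math/0703462.
* [RRS] R. Richardson, G. Röhrle, R. Steinberg, *Parabolic subgroups with abelian unipotent radical*, Invent. Math. 110 (1992).
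* [RYY] C. Robichaux, H. Yadav, A. Yong, *Equivariant cohomology, Schubert calculus, and edge labeled tableaux*, in Facets of Algebraic Geometry II (2022).
* [Sch] A. Schofield, *General representations of quivers*, Proc. London Math. Soc. 65 (1992).
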